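\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem*{MT}{Main Theorem}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\sR}{\mathsf R}
\newcommand{\sM}{\mathsf M}
\newcommand{\sC}{\mathsf C}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\dd}{\mathfrak d}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\begin{document}
\title[A floating phase in chiral clock models]{Chiral clock models: A floating incommensurate phase at low temperature}
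\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the nearest-neighbor $p$-state chiral clock model on the square lattice, for every even $p\ge4$. We prove that it has a floating phase, as predicted by Ostlund in 1981. In an open region of parameters that reaches down to zero temperature, the correlation of domain walls decays as a power of the distance. It oscillates with a wave number that is a continuous and strictly increasing function of the chirality. The winding of the spins around a large torus follows the same wave number, with approximately Gaussian fluctuations of order one. Dislocations are allowed, so the model has no height function and no conserved wall number. The proof uses a Grassmann representation and a fermionic Renormalization Group. We construct its line of infrared fixed points by comparing two emergent Ward identities, whose ratio is conserved by the flow.
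\end{abstract}
\maketitle

\section{Introduction}

When two periodicities compete in a two-dimensional system, the expected outcome is a \emph{floating phase}. Correlations decay as a power of the distance, and they oscillate with a wave number that drifts continuously with the parameters, without locking to the lattice. The standard lattice models for this phenomenon are the axial next-nearest-neighbor Ising (ANNNI) model and the \emph{chiral clock model} of Ostlund \cite{O} and Huse \cite{H}. In the latter, the spins take values in $\Z_p$, and a parameter $\Delta$ favors a rotation of the spin along one axis. At $\Delta=1/2$ a straight domain wall, across which the spin increases by one unit, costs no energy.

The accepted picture at low temperature treats the walls as world lines of free fermions \cite{PT,VB,O}. It neglects \emph{dislocations}, the points where $p$ walls end together, which have positive density at every positive temperature. An energy-entropy argument suggests that they destroy the floating phase if $p^2<8$, and are harmless at low temperature if $p^2>8$ \cite{CFHLB,O}. This leads to the prediction that, for $p\ge3$, a floating phase opens from the point $\Delta=1/2$ at zero temperature. Such phases are still being studied numerically \cite{NM,KM}. To our knowledge, the prediction has not been proved for any $p$.

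In this paper we prove it for all even $p$.

\begin{MT}
Let $p\ge4$ be even. At every sufficiently low temperature there is an interval of values of $\Delta$ around $1/2$ in which the chiral clock model is floating. In every translation invariant Gibbs state, the correlation of the wall density has an oscillating part
\[
A_0\,r^{-2\nu}\cos(2qx_1),\qquad A_0>0,
\]
where $r$ is a Euclidean norm of the separation $x$. The wave number $q$ is continuous and strictly increasing in $\Delta$. Up to fluctuations of order one, the spins rotate by $Lq/\pi$ units around a torus of width $L$.
\end{MT}

Precise statements are in Theorems \ref{th:1} and \ref{th:2}. As the temperature tends to zero, the interval can be taken to fill an arbitrarily large fraction of the predicted one. The absence of locking is in contrast with three dimensions, where one finds sequences of commensurate phases \cite{YF,DS}.

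The strategy comes from the work of Giuliani, Mastropietro and Toninelli on non-integrable dimers \cite{GMT}. They write the model as a system of weakly interacting fermions, tune its Fermi points and velocities, and compare it with a continuum infrared fixed point. Exact information then comes from confronting two Ward identities for the same vertex. One is the conservation law of the lattice model, and the other is a chiral identity of the continuum theory.

In the clock model the lattice conservation law is false. What survives is a $\Z_p$ symmetry, which together with the Pauli principle makes every dislocation term irrelevant. Both Ward identities are therefore emergent, and we confront them inside the Renormalization Group (RG). We attach two Noether currents to a Wilsonian interaction and show that one RG step transports both exactly. They have components along the same eigenvector, so the ratio of these components is conserved. To first order, this ratio is proportional to the quartic coupling. Hence the coupling cannot flow, and there is a line of fixed points (Theorem \ref{th:3}). The argument is short enough that we can give the multiscale analysis in full. The results we import are the cluster expansion, the fermionic tree formula, a determinant bound, and the description of Gibbs states as tangents to the pressure.

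\subsection{Related works}
Fr\"ohlich and Spencer \cite{FS} proved that the non-chiral clock model has an intermediate massless phase when $p$ is large. A massless incommensurate phase was found, by exact methods, in the superintegrable chiral Potts quantum chain \cite{AMP}. The closest rigorous results concern models in which dislocations are excluded by definition: interacting and weakly non-planar dimers \cite{GMT,GRT}, and tilted solid-on-solid and Ising interfaces \cite{LL1,LL2}.

The vanishing of the Luttinger beta function is known. It was proved in \cite{BGPS} using an exact solution, and in \cite{BM} using Ward identities and Schwinger--Dyson equations; the link with Ward identities goes back to \cite{DM}. We take the treatment of the field strength from \cite{BGPS,BM}. The Banach space formulation is modelled on \cite{GMR}, where a construction of the Luttinger fixed points in this form is suggested as a problem. The composite fields of Section \ref{sec:ward} are familiar in the physics literature on the exact RG \cite{IIS}, and the conservation of their ratio is a form of 't Hooft's anomaly matching.

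\subsection{Organization of the article}
Section \ref{sec:model} contains the definitions and results, and Section \ref{sec:grass} the Grassmann representation. The fixed points are constructed in Section \ref{sec:IR}. In Section \ref{sec:proof} we deduce Theorems \ref{th:1} and \ref{th:2} from a comparison statement, which is proved in Section \ref{sec:RG}. The Appendix contains the bounds on one Gaussian integration.

\section{Model and main results}\label{sec:model}

\subsection{Definition of the model}
We write $x=(x_0,x_1)\in\Z^2$, and call $e_0$ vertical and $e_1$ horizontal. The spins $n_x\in\Z_p$ have increments $d^i_x=n_{x+e_i}-n_x$. The Gibbs weight is $e^{-H}$, with
\begin{equation}\label{eq:H}
-H=K_0\sum_x\cos\Big(\frac{2\pi}p d^0_x\Big)+K_1\sum_x\cos\Big(\frac{2\pi}p(d^1_x-\Delta)\Big),\qquad 0\le\Delta\le1 .
\end{equation}
The model of \cite{O,H} with equal couplings has $K_0=K_1=1/T$. A local function is \emph{invariant} if it depends only on the increments. An example is the wall density $\rho_x=\mathbf 1\{d^1_x=1\}$. We denote translations by $\tau_x$ and covariances by $\E(f;f')$. The model is symmetric under the reflection
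\begin{equation}\label{eq:refl}
n_{(x_0,x_1)}\mapsto-n_{(x_0,1-x_1)}.
\end{equation}

Normalize the bond weights so that the increment $0$ has weight $1$. A vertical increment $\pm1$ and a horizontal increment $1$ then have the respective weights
\[
w=e^{-K_0(1-\cos\frac{2\pi}p)},\qquad \zeta=\exp\Big(2K_1\sin\frac\pi p\,\sin\frac{\pi(2\Delta-1)}p\Big).
\]
We replace $\Delta$ by the parameter $\mu$ defined by $\zeta=1+w\mu$, which is smooth and strictly increasing in $\Delta$.

On the torus $\Z_M\times\Z_L$ we sum over all twisted boundary conditions. That is, $\PP_L$ is the measure with weight $e^{-H}$ on the increment fields satisfying
\begin{equation}\label{eq:closed}
d^1_{x+e_0}-d^1_x=d^0_{x+e_1}-d^0_x\quad\text{in }\Z_p .
\end{equation}
The \emph{winding} $\cW=\sum_{x_1}d^1_{(x_0,x_1)}\in\Z_p$ does not depend on the row $x_0$. Any local limit of these measures, completed by an independent uniform $n_0$, is a translation invariant Gibbs state.

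\subsection{The free fermion approximation}
Walls that only move sideways by single steps are approximately described by the operator with symbol
\begin{equation}\label{eq:D}
\cD(k)=1-\zeta e^{ik_0}(1+2w\cos k_1).
\end{equation}
Here and below, the symbol of a convolution operator is its eigenvalue on $e^{-ik\cdot x}$, and we use one letter for both. If $|\mu|<2$ and $w$ is small, $\cD$ has two zeros $(0,\pm q)$, with $2\cos q\approx-\mu$. So the predicted floating window is $|\mu|<2$, to leading order in $w$.

\subsection{Main results}
Fix an even $p\ge4$ and $\eps_0\in(0,1)$. Both theorems hold for
\begin{equation}\label{eq:region}
K_0\ge K,\qquad K_1\ge K,\qquad|\mu|\le2-\eps_0,
\end{equation}
where $K$ is large enough. Both $K$ and the constants in $O(w)$ depend only on $p$ and $\eps_0$.

\begin{Theorem}\label{th:1}
All translation invariant Gibbs states agree on invariant local functions. There are real numbers $q,v,\nu,A_0,A_1,A_2$ such that, with $r=(v^2x_0^2+x_1^2)^{1/2}$,
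\begin{equation}\label{eq:main}
\E(\rho_0;\rho_x)=A_0\frac{\cos(2qx_1)}{r^{2\nu}}+A_1\frac{v^2x_0^2-x_1^2}{r^4}+\frac{A_2}{r^2}+O(r^{-5/2})
\end{equation}
as $r\to\infty$ at fixed parameters. They satisfy
\[
A_0,A_1=\frac1{2\pi^2}+O(w),\quad A_2=O(w),\quad\nu=1+O(w),\quad v=2w\sin q\,(1+O(w)).
\]
The function $\mu\mapsto q-\arccos(-\mu/2)$ is $O(w)$ and has Lipschitz constant $O(w)$. In particular, $q$ is continuous and strictly increasing in $\Delta$.
\end{Theorem}

Call a torus \emph{good} if $M=\lceil L/v\rceil$ and $|\sin Lq|\ge1/2$. There are infinitely many good tori, because the mean of $\sin^2Lq$ over $L$ is $1/2$.

\begin{Theorem}\label{th:2}
On all sufficiently large good tori, for every $k\in\Z_p$,
\[
\bigg|\PP_L(\cW=k)-\frac{\sum_{N\equiv k\ (\mathrm{mod}\ p)}e^{-\frac\pi2(N-Lq/\pi)^2}}{\sum_{N\in\Z}e^{-\frac\pi2(N-Lq/\pi)^2}}\bigg|\le\eps_0 .
\]
\end{Theorem}

In a disordered phase one expects $\cW$ to become uniform, and in a ferromagnetic phase to concentrate at $0$. Theorem \ref{th:2} shows that neither happens. The spins stay coherent on arbitrarily large scales, with a pitch that varies continuously.

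\begin{Remark}
For $p=4$, put $e^{i\pi(2n+1)/4}=(s+is')/\sqrt2$ with $s,s'=\pm1$. Then \eqref{eq:H} describes two nearest-neighbor Ising models coupled by $s_xs'_{x+e_1}-s'_xs_{x+e_1}$. So a floating phase occurs in an Ising system with finite-range pair interactions.
\end{Remark}

\begin{Remark}
We do not treat odd $p$, the ANNNI model, or the transitions at the ends of the window. For odd $p$ a dislocation is not a local function of the fermions. The same is true of a single spin, and we do not obtain the asymptotics of the spin-spin correlation. Bosonization predicts $A_2=0$, which we neither prove nor use.
\end{Remark}

\section{Grassmann integral representation}\label{sec:grass}

Attach Grassmann variables $\psi^\pm_x$ to the horizontal bond $(x,x+e_1)$, normalized by $\int e^{-\psi^+\psi^-}=\int e^{-\psi^+\psi^-}\psi^-\psi^+=1$. Let $M\ge L$. For $\theta\in\{0,1\}^2$ and a $p$-th root of unity $\varpi$, impose
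\[
\psi^\pm_{x+Me_0}=(-1)^{\theta_0}\varpi^{\pm1}\psi^\pm_x,\qquad\psi^\pm_{x+Le_1}=(-1)^{\theta_1}\psi^\pm_x,
\]
and set $c_\theta=(-1)^{(1+\theta_0)(1+\theta_1)}$. The \emph{charge} of a monomial is the number of its $\psi^+$ minus the number of its $\psi^-$. For a Grassmann series $F$ on $\Z^2$, let $|F|$ be the sum of the moduli of its coefficients, where a monomial at $y_1,\dots,y_n$ has weight $\kappa_1^ne^{\max|y_i|}$. Put $E_x=\psi^+_{x+e_0}\psi^-_x$.

\begin{Proposition}\label{prop:grass}
Fix $\kappa_1\ge1$, let $K_0,K_1$ be large, and let $|\mu|\le2$. With the normalized bond weights,
\begin{equation}\label{eq:grass}
\sum_de^{-H}\varpi^{\cW}=\frac12\sum_\theta c_\theta Z_{\theta,\varpi},\qquad Z_{\theta,\varpi}=\int D\psi\,e^{-(\psi^+,\cD\psi^-)+\sum_x\tau_xU^L},
\end{equation}
and $|Z_{\theta,\varpi}|\le\sum_de^{-H}$. Moreover:
\begin{enumerate}
\item $|U^L-U|\le Ce^{-cL}$, where $U$ is independent of the torus and of $\theta,\varpi$, and $|U|+|\partial_\mu U|\le Cw^2$. The series $U$ is real and is invariant under $\psi^\pm_{(x_0,x_1)}\mapsto\pm i\psi^\pm_{(x_0,-x_1)}$.
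\item Let $\varpi=1$, and let $f,f'$ be invariant local functions. Inserting $f$ on the left of \eqref{eq:grass} amounts to inserting a series $O^L_f$ in the integrals, and $|O^L_f-O_f|\to0$ for some $O_f$ of finite norm. The product $f\,\tau_xf'$ is represented in the same sense by $O_f\,\tau_xO_{f'}$ plus a term of norm $O(e^{-c|x|})$. The series $O_{\rho_0}$ has the symmetries of $U$, and $|O_{\rho_0}-E_0|\le Cw$.
\item Let $\tilde f$ be the image of $f$ under \eqref{eq:refl}, and multiply the weight by $\prod_x(1+t\tau_xf)(1+t\tau_x\tilde f)$. For real $f$ and sufficiently small real $t$, depending on $f$ and $w$, the same statements hold, with continuous dependence on $t$.
\end{enumerate}
All monomials in these series have charge divisible by $p$.
\end{Proposition}

\begin{proof}
\emph{Pieces.} Label each plaquette by its lower left corner. Cut each row of plaquettes at the vertical bonds with $d^0=0$. The resulting intervals, with the increments on their bonds, are the \emph{pieces}. The weight of a piece is the product of the weights of its vertical and bottom bonds. Its monomial is the product of the $\psi^+$ on its odd top bonds from left to right, followed by the product of the $\psi^-$ on its odd bottom bonds from right to left. Parity makes sense because $p$ is even. If a row has no cut, we average the monomial over the $L$ starting points.

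By \eqref{eq:closed}, the top and bottom increments of a piece have the same sum in $\Z_p$. In particular its monomial is even. Call a horizontal bond \emph{bad} if $d^1\notin\{0,1\}$. Its weight is then at most $e^{-cK_1}$. Each bad bond in row $0$ receives the extra factor $\varpi^{d^1-[d^1]}$, where $[d^1]\in\{0,1\}$ is the parity.

\emph{Signs.} Integrate the product of all the monomials of a configuration against $e^{-\sum\psi^+_x\psi^-_x}$. Since the monomials are even, those of one row can be nested into a single monomial, ordered in the same way from some starting point. Moving the starting point past a variable gives the sign $(-1)^{\cW-1+\theta_1}$. When all starting points agree, the integral over each row of bonds gives $1$, and closing the vertical direction gives $(-1)^{(1+\theta_0)\cW}\varpi^{\cW}$, including the extra factors. The integral is thus $(-1)^{(1+\theta_0)\cW}\varpi^{\cW}I$, where $|I|\le1$, $I$ is independent of $\theta_0$, and $I=1$ if $\theta_1\equiv\cW+1$ modulo $2$. The sum over $\theta_0$ with coefficients $c_\theta/2$ selects exactly this value of $\theta_1$. This proves \eqref{eq:grass} and the bound on $Z_{\theta,\varpi}$, once we identify the sum over configurations with the stated integral.

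\emph{Polymers.} A piece is \emph{trivial} if it is one plaquette without bad bonds. The two trivial pieces at $x$ add up to $1+\zeta E_x=e^{\zeta E_x}$. Join two non-trivial pieces if they share a bad bond, and call the resulting components \emph{polymers}. Conversely, take polymers with disjoint sets of plaquettes, and trivial pieces elsewhere. The integral vanishes unless the parities match on every horizontal bond. If they match, we obtain exactly one configuration, because both sides of a bad bond lie in the same polymer. After extracting $\prod_xe^{\zeta E_x}$ we therefore have a hard-core gas with the commuting activities
\[
a(\Gamma)=\prod_{\text{pieces of }\Gamma}(\text{weight}\times\text{monomial})\prod_{x\in\Gamma}(1-\zeta E_x).
\]
The equality of top and bottom sums has two consequences. First, the charge of $a(\Gamma)$ is divisible by $p$, since each bad bond occurs once as a top and once as a bottom. Second, $a(\Gamma)$ does not depend on which row is called row $0$: moving that row changes the boundary phases and the extra factors by opposite amounts. So the gas is translation invariant, and a polymer with fewer than $L/2$ plaquettes has the same activity as its lift to the plane.

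A piece with $l\ge2$ plaquettes has weight at most $2^lw^{l-1}$, and a non-trivial piece with one plaquette has weight at most $e^{-cK_1}$. At most $C^l$ polymers with $l$ plaquettes contain a given plaquette. We use the following form of the cluster expansion \cite{KP,U}. If $\sum_{\Gamma\ni x}\|a(\Gamma)\|e^{(1+u)|\Gamma|}\le1$ for all $x$, the logarithm of the gas is the sum of its cluster series, and the clusters containing $x$ are absolutely summable with weight $e^{u\sum_i|\Gamma_i|}$, with sum at most $1$. This applies to the submultiplicative norm with weights $\kappa_1^n$, for any fixed $u$, once $w$ and $e^{-cK_1}$ are small. We share each cluster equally among its plaquettes. Clusters of total size at least $L/2$ contribute $O(e^{-cL})$ per site.

In the plane, a column of bad bonds must begin and end at non-zero vertical increments. Hence every polymer has such an increment, and one with exactly one of them has no bad bond. It is then a single step of a wall, with activity $w\zeta\psi^+_{x+e_0\pm e_1}\psi^-_x$. These terms complete the quadratic form \eqref{eq:D}. All other clusters carry at least two factors bounded by $w$. Comparing with the majorant at a fixed small value of $w$ gives $|U|\le Cw^2$. The logarithmic $\mu$-derivative of each bond weight is $O(w)$, so the same bound holds for $\partial_\mu U$.

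The reflection \eqref{eq:refl} reverses the order of the $l$ variables $\psi^+$ and of the $l'$ variables $\psi^-$ of a piece. As $l-l'$ is even, the resulting sign is $(-1)^{l(l-1)/2+l'(l'-1)/2}=i^{l-l'}$. This proves (1).

\emph{Observables.} Expand a product $\prod_i(1+t_if_i)$, where $f_i$ depends on a rectangle of plaquettes. For each selected $f_i$, join all pieces meeting its rectangle, trivial or not, and include $t_if_i$ in the activity. For small $t_i$ the convergence criterion still holds. This gives (3), and differentiating in one or two $t_i$ gives (2). For $\rho_0$ take the rectangle to be the plaquette $0$. The only cluster without a non-zero vertical increment then contributes $\zeta E_0$.
\end{proof}

\section{The infrared fixed point theory}\label{sec:IR}

\subsection{Observables and interactions}
We now consider fields $\psi^\pm_\om(x)$, with $x\in\R^2$ and $\om=\pm$. Let $D_\om=\partial_0+i\om\partial_1$, with symbol $-ik_0+\om k_1$. Let $\chi:\R^2\to[0,1]$ be smooth and radial, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. We denote by $P_g$ the Gaussian integration with $\int P_g\,\psi^-_\om(x)\psi^+_\om(y)=g_\om(x-y)$ and all other pairings zero. The integration $P_{\chi/D}$ only sees \emph{band-limited} fields, with Fourier support in $|k|\le2$. On these, the smoothed field $\tilde\psi=\chi(\cdot/2)\psi$ equals $\psi$.

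An \emph{observable} is a series
\[
F=\sum_{n\ge0}\sum_{\underline\iota}\int F_{\underline\iota}(dy)\,\psi_{\iota_1}(y_1)\cdots\psi_{\iota_n}(y_n),
\]
where each $\iota_i$ labels one of the four fields. The kernels are antisymmetric complex measures, and all charges are divisible by $p$. The observables form a Banach algebra $\cA_{\kappa,N}$ under
\[
\|F\|_{\kappa,N}=\sum_n\kappa^n\sum_{\underline\iota}\int|F_{\underline\iota}|(dy)\,(1+\max_i|y_i|)^N .
\]
The \emph{axial charge} of $\psi^\pm_\om$ is $\pm\om$.

An \emph{interaction} at step $j\ge0$ is a family $V=(F_\xi)$ of observables without constant term, indexed by $\xi=(m,G_0,G_1)\in\Z^3$, with $F_\xi$ of axial charge $m$. It stands for
\begin{equation}\label{eq:int}
\sum_\xi\int dx\,e^{iQ_{j,\xi}\cdot x}\tau_xF_\xi,\qquad Q_{j,\xi}=\frac{\gamma^j}\eta\Big(\frac{2\pi G_0}v,\ mq+2\pi G_1\Big).
\end{equation}
The oscillating factors record the underlying lattice. Here $\gamma$ is large, $q$ lies in a fixed compact subset of $(0,\pi)$, $cw\le v\le3w\le1$, and $8\eta<\operatorname{dist}(2q,2\pi\Z)$.

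The \emph{symbol} of $V$ is the family of Fourier transforms of its kernels, restricted to $|k_i|\le2$ and $\sum_ik_i=Q_{j,\xi}$. Interactions with equal symbols agree on band-limited fields, in the plane or on a torus. Call a term of degree $n$ \emph{admissible} if $|G_0|\le wn$, $|G_1|\le n$, and, when $n\le4$, either $\xi=0$ or $|m|=4$. Any other term has $|Q_{j,\xi}|>2n$, and so vanishes on band-limited fields. Let $\cB_{\kappa,N}$ be the space of interactions with only admissible terms, with norm $\sum_\xi\|F_\xi\|_{\kappa,N}$. Write $V^{\neq}$ for the part of $V$ with $\xi\ne0$.

Since $p\ge4$, a quadratic term has charge zero. An admissible one is therefore of type $\psi^+_\om\psi^-_\om$. The \emph{local part} of $V$ is the interaction with the single component
\begin{equation}\label{eq:loc}
(\cL V)_0=-\sum_\om\tilde\psi^+_\om(\sigma_\om+z_\om D_\om+\delta_\om D_{-\om})\tilde\psi^-_\om+\lambda F_4,\qquad F_4=\tilde\psi^+_+\tilde\psi^-_+\tilde\psi^+_-\tilde\psi^-_-,
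\end{equation}
all fields being at the origin. The couplings are chosen so that the symbol of $(V-\cL V)_0$ vanishes at zero momentum in degree $4$, and vanishes there together with its gradient in degree $2$. One quartic coupling suffices, because a product of four fields at one point vanishes unless the fields are distinct. Set $z=(z_++z_-)/2$ and $F_{\rm kin}=\sum_\om\tilde\psi^+_\om D_\om\tilde\psi^-_\om$.

We use the following symmetries of $P_{\chi/D}$:
\begin{itemize}
\item[(S1)] $\psi^\pm_\om\mapsto\psi^\pm_{-\om}$, together with complex conjugation of the coefficients;
\item[(S2)] $\psi^\pm_\om(x_0,x_1)\mapsto\pm i\psi^\pm_{-\om}(x_0,-x_1)$;
\item[(S3)] $\psi^\pm_\om\mapsto u_\om^{\pm1}\psi^\pm_\om$, with $|u_+|=|u_-|=1$;
\item[(S4)] $\psi^\pm_\om(x)\mapsto u^{\om/2}\psi^\pm_\om(ux)$, with $|u|=1$ and $x$ identified with $x_0+ix_1$.
\end{itemize}
The clock model has only (S1) and (S2). Let $\cB_*$ be the subspace of interactions with $V^{\ne}=0$ that are invariant under (S2)--(S4). On $\cB_*$ we have $\sigma_\om=\delta_\om=0$ and $z_\om=z$.

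\subsection{The renormalization map}
Let $\chi_\gamma=\chi(\gamma\,\cdot)$. Given $V$, move the term $-zF_{\rm kin}$ into $P_{\chi/D}$, and split the resulting covariance as
\begin{equation}\label{eq:split}
\frac\chi{(1+z\chi)D}=f+\frac{\chi_\gamma}{(1+z)D}.
\end{equation}
The symbol $f$ is smooth and odd, is analytic in $z$ for $|z|<1/2$, and vanishes for $|k|\le1/\gamma$. The substitution
\begin{equation}\label{eq:dil}
\psi(x)\to(\gamma(1+z))^{-1/2}\psi(x/\gamma)
\end{equation}
brings the last covariance in \eqref{eq:split} back to $\chi/D$. With $\hat V=V+zF_{\rm kin}$, define
\begin{equation}\label{eq:maps}
\begin{gathered}
\sR_jV=\sS\sum_{n\ge1}\frac1{n!}\cE^T_f(\hat V^{;n}),\qquad\sM_j(V)F=\sS'\sum_{n\ge0}\frac1{n!}\cE^T_f(F;\hat V^{;n}),\\
\sC_j(V)(F,F')=\sS'\sum_{n\ge0}\frac1{n!}\cE^T_f(F;F';\hat V^{;n}).
\end{gathered}
\end{equation}
Here $\cE^T_f$ is the truncated expectation over a fluctuation field of covariance $f$ added to $\psi$, and $\hat V^{;n}$ denotes $n$ copies of $\hat V$. In $\sR_j$, the position of the first copy serves as the integration variable in \eqref{eq:int}, and the labels $\xi$ add up.

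The operation $\sS'$ applies \eqref{eq:dil} and then replaces $\psi$ by $\tilde\psi$ in the quadratic terms. The operation $\sS$ consists of four steps. Delete constants and inadmissible terms. Translate each quadratic monomial so that $\psi^+$ is at the origin. Apply \eqref{eq:dil}, with the Jacobian $\gamma^2$ of the $x$-integral. Finally, replace $\psi$ by $\tilde\psi$ in degrees at most $6$. Apart from the dilation and the deleted constants, these steps change nothing on band-limited fields.

The symbol of $\sR_jV$ depends only on that of $V$, because all lines of all graphs carry momenta $|k|\le2$. The maps commute with (S1) and (S2). If $V^{\ne}=0$, they do not depend on $j$, which we then omit, and they commute with (S3) and (S4) as well.

The integral of $|f|$ is bounded uniformly in $\gamma$. So $f$ has a determinant bound $b\ge1$ independent of $\gamma$; see the Appendix. We take $b$ large enough to cover also the periodized covariances of Section \ref{sec:thermo}, and fix $\kappa=16b$. The index $\kappa$ is omitted from now on. We use $N\le10$, with $N\ge2$ for interactions, and omit $N$ when it is immaterial. Constants $C_0$ are independent of $\gamma$, while constants $C$ may depend on it.

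\begin{Proposition}\label{prop:map}
For $\gamma$ large, the following holds in a neighborhood of $0$ in $\cB$, uniformly in $j,q,v,w,\eta$.
\begin{enumerate}
\item The three maps are bounded analytic functions of $V$. The operator $\sM_j(V)$ is bounded from $\cA_{\kappa/2,N}$ to $\cA_{\kappa,N}$, and
\begin{equation}\label{eq:Cbound}
\|\sC_j(V)(F,\tau_xF')\|_0\le C(1+|x|)^{-N}\|F\|_N\|F'\|_N .
\end{equation}
\item The differential $d\sR$ at $0$ is independent of $j$ and has norm at most $C_0\gamma$. On local interactions it multiplies $\sigma_\om$ by $\gamma$, replaces $z_\om$ by $z_\om-z$, and fixes $\delta_\om$ and $\lambda$. Moreover,
\[
\|(1-\cL)\,d\sR\,V\|\le C_0\gamma^{-1}\|V\|,\qquad\|(d\sR\,V)^{\ne}\|\le C_0\gamma^{-2}\|V^{\ne}\| .
\]
\item Modulo constants, $\sM(0)$ has norm at most $C_0\gamma^{-1}$. The four monomials $\tilde\psi^+_\om\tilde\psi^-_{\om'}$ are eigenvectors with eigenvalue $\gamma^{-1}$. If $N\ge1$, the norm on the quotient by their span is at most $C_0\gamma^{-2}$.
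\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:tree}, the sums in \eqref{eq:maps} converge for small $V$ as maps from the index $\kappa/2$ to the index $\kappa/4$. Their terms with a single argument have norm at most $1$. Passing back to the index $\kappa$, the operations $\sS$ and $\sS'$ cost at most $C_08^n\gamma^{2-n/2}$ and $C_08^n\gamma^{-n/2}$ in degree $n$. This proves (1).

The local monomials are reproduced exactly, with their scaling factors, because $\chi(k/2\gamma)=1$ on the support of $\chi(k/2)$. The self-contractions of $F_4$ vanish because $f$ is odd.

For $n\le6$, expand $\prod_i\tilde\psi_{\iota_i}(y_i/\gamma)$ around $y=0$. The kernel of $\tilde\psi$ is a Schwartz function. Hence, for $l\le\min(2,N)$, the remainder after the terms of order less than $l$ has norm at most $C_0\gamma^{-l}(1+\max|y_i|)^N$. To see this, use Taylor's formula when $\max|y_i|\le\gamma$ and the triangle inequality otherwise. For $\xi=0$, take $l=2$ in degree $2$ and $l=1$ in degree $4$. The Taylor polynomial is the local part, which gives the factor $\gamma^{-1}$.

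For $\xi\ne0$ there is no quadratic term. A quartic term has $|m|=4$ and involves only two of the four fields. Its Taylor terms of orders $0$ and $1$ contain three undifferentiated fields at one point, so they vanish. In degree $6$ the term of order $0$ vanishes for the same reason. This gives the factor $\gamma^{-2}$. Part (3) follows from the case $n=2$, $l=1$.
\end{proof}

We fix $\gamma$ so large that $C_0\le\gamma^{1/20}$. For small $V\in\cB_*$ and $N\ge1$, perturbation theory shows that $\sM(V)$, modulo constants, has four eigenvalues of modulus between $\gamma^{-1.01}$ and $\gamma^{-0.99}$. The rest of its spectrum has modulus less than $\gamma^{-1.9}$. The monomials $\psi^+_\om\psi^-_{\om'}$ transform by four distinct characters of (S3)--(S4). Hence there are analytic eigenvectors $O_a$, $a=(\om,\om')$, with eigenvalues $\Lambda_a$ and dual functionals $\ell_a$.

Let $\mathfrak m_a(F)$ be the coefficient of $\psi^+_\om\psi^-_{\om'}$ in $F$ when the fields are constant, and normalize $\mathfrak m_a(O_a)=1$. By symmetry, $\mathfrak m_a(O_{a'})=0$ for $a'\ne a$. Therefore
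\begin{equation}\label{eq:ell}
\ell_a(F)=\lim_{j\to\infty}\Lambda_a^{-j}\,\mathfrak m_a(\sM(V)^jF).
\end{equation}
Write $[F]$ for the symbol of $\int\tau_xF\,dx$, with constants ignored. Both $\mathfrak m_a(F)$ and $[\sM(V)F]$ are determined by $[F]$. By \eqref{eq:ell}, so is $\ell_a(F)$.

\subsection{Emergent Ward identities}\label{sec:ward}
Fix $\om$ and omit it from the fields and from $D$. Let $\dd^\pm$ be the left derivative with respect to $\psi^\pm$, and put
\[
\Gamma=\frac{1-\chi}D,\qquad\Psi^\pm=\psi^\pm+\Gamma\dd^\mp,\qquad\Pi^\pm=\chi\dd^\pm-D\psi^\mp .
\]
With $\alpha(x)=x_0+ix_1$, consider the operator
\begin{equation}\label{eq:X}
X_\om=(\Pi^+,\alpha\Psi^+)-(\Pi^-,\alpha\Psi^-),
\end{equation}
where $(\cdot,\cdot)$ is the bilinear integral pairing. For a convolution operator $g$, the commutator $\dot g=[\alpha,g]$ is again a convolution operator. In particular $\dot D_+=0$ and $\dot D_-=-2$. The kernels of $D$ and $\Gamma$ are odd, and that of $\chi$ is even. Expanding \eqref{eq:X} and using $\chi\alpha+\Gamma\alpha D=\alpha+\dot D\Gamma$, we find
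\begin{equation}\label{eq:X2}
X_\om=\dot D\,(\psi^+,\psi^-)-\sum_\pm\pm\big((\alpha+\dot D\Gamma)\psi^\pm,\dd^\pm\big)+(\dd^+,h\,\dd^-),
\end{equation}
where
\[
h=\chi\dot\Gamma-\Gamma\dot\chi=-\frac{\dot\chi}D-\frac{\chi(1-\chi)\dot D}{D^2}.
\]
The constants produced by reordering cancel between the two terms of \eqref{eq:X}.

The symbol $h$ is smooth and supported in $1\le|k|\le2$. The kernel of $\Gamma$ is integrable with all its moments. If $V\in\cB_*$, the term containing $\alpha$ multiplies each kernel of $V$ by $-\sum\pm\alpha(y_i)$, where the sum is over the fields of index $\om$. This factor is translation invariant, by (S3). Therefore
\[
e^{-V}X_\om e^V=\int\tau_xJ_\om(V)\,dx,
\]
where $J_\om$ is a continuous polynomial of degree two from $\cB_*$, with norm $\|\cdot\|_{\kappa,N}$, to $\cA_{\kappa/2,N-1}$. The symbol $[J_\om(V)]$ depends only on the symbol of $V$, since the factor above acts as a derivative tangent to $\sum k_i=0$.

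\begin{Proposition}\label{prop:ward}
For small $V\in\cB_*$ and $\om=\pm$,
\begin{equation}\label{eq:ward}
[\sM(V)J_\om(V)]=\gamma^{-1}[J_\om(\sR V)].
\end{equation}
Moreover, as $s\to0$,
\begin{equation}\label{eq:anomaly}
[J_-(sF_4)]=-2[\psi^+_-\psi^-_-]+O(s),\qquad[J_+(sF_4)]=-\frac s{2\pi}[\psi^+_-\psi^-_-]+O(s^2).
\end{equation}
\end{Proposition}

\begin{proof}
By analyticity it suffices to prove \eqref{eq:ward} order by order in $V$ and $z$, treated as independent variables, for $V$ of finite degree. We restrict the $x$-integral defining $V$ to a large ball. This cutoff is removed at the end in each connected term, by dominated convergence. We are then dealing with polynomial functionals, which we evaluate on Schwartz fields.

Let $\sT$ be multiplication by $\exp\big(z\sum_\om(\psi^+_\om,D_\om\psi^-_\om)\big)$, followed by convolution with $P_f$. Vacuum graphs made only of $z$-vertices are omitted. Commuting an operator through the first step replaces $\dd^\pm$ by $\dd^\pm-zD\psi^\mp$. By Gaussian integration by parts, the second step replaces $\psi^\pm$ by $\psi^\pm+f\dd^\mp$. Since $\chi=1$ on the support of $\chi_\gamma$, \eqref{eq:split} gives $\chi-(1+z\chi)Df=\chi_\gamma$. Hence
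\[
\sT\,\Pi^\pm=\big(\chi_\gamma\dd^\pm-(1+z\chi)D\psi^\mp\big)\sT .
\]
On fields with Fourier support in $|k|\le2/\gamma$, the bracket equals
\[
\Pi'^\pm=\chi_\gamma\dd^\pm-(1+z)D\psi^\mp,
\]
and it has Fourier support in the same disc. At momenta $|k|\le1$ we have $\Psi^\pm=\psi^\pm$, so at those momenta
\[
\sT\,\Psi^\pm=\Psi'^\pm\,\sT,\qquad\Psi'^\pm=\psi^\pm+\frac{1-\chi_\gamma}{(1+z)D}\dd^\mp .
\]
Replace $\alpha$ by $\alpha(x)\phi(x/R)$, where $\phi(0)=1$ and $\phi$ has a smooth Fourier transform of compact support. For large $R$, only momenta $|k|\le1$ of $\Psi^\pm$ enter its pairing with $\Pi'^\pm$. Letting $R\to\infty$, we get $\sT X_\om=X'_\om\sT$ on the fields in question, where $X'_\om$ is \eqref{eq:X} with primed operators.

Under \eqref{eq:dil}, $\Psi'(x)$ becomes $(\gamma(1+z))^{-1/2}\Psi(x/\gamma)$, and $\Pi'(x)$ becomes $(\gamma(1+z))^{1/2}\gamma^{-2}\Pi(x/\gamma)$. As $\alpha$ is linear, $X'_\om$ becomes $\gamma X_\om$. Now apply the identity to $e^V$, divide by $\sT e^V$, and dilate. The two sides have the symbols $\gamma^2[\sM(V)J_\om(V)]$ and $\gamma[J_\om(\sR V)]$. This is \eqref{eq:ward}.

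The first formula in \eqref{eq:anomaly} is the first term of \eqref{eq:X2}. For $\om=+$ we have $\dot D=0$, and the term with $\alpha$ differentiates the constant symbol of $F_4$. At first order there remains $-s\,h(0)\psi^+_-\psi^-_-$, where $h(0)$ is the value of the kernel at the origin. Put $\varrho=|k|$. The symbol of $\dot\chi$ is $(-i\partial_{k_0}+\partial_{k_1})\chi=D_+(k)\chi'(\varrho)/\varrho$. Thus
\[
h(0)=-\int\frac{dk}{(2\pi)^2}\frac{\chi'(\varrho)}\varrho=\frac1{2\pi}.\qedhere
\]
\end{proof}

\subsection{The line of fixed points}

\begin{Theorem}\label{th:3}
For small complex $\lambda$ there is an analytic family $V_\lambda=\lambda F_4+O(\lambda^2)$ in $\cB_*$, with quartic coupling $\lambda$, such that $\sR V_\lambda=V_\lambda$. The leading eigenvalues of $\sM(V_\lambda)$ are
\[
\Lambda_{++}=\Lambda_{--}=\gamma^{-1},\qquad\Lambda_{+-}=\Lambda_{-+}=\gamma^{-\nu},\qquad\nu=1+O(\lambda).
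\]
For real $\lambda$, the interaction $V_\lambda$ is invariant under (S1) and $\nu$ is real.
\end{Theorem}

\begin{proof}
On $\cB_*$ use the coordinates $\lambda$ and $Y=(z,(1-\cL)V)$. By Proposition \ref{prop:map}, the $Y$-block of $d\sR$ has spectral radius less than $1$. The implicit function theorem solves the $Y$-component of the fixed point equation. We obtain $V_\lambda$ with
\[
\sR V_\lambda=V_\lambda+\beta F_4,\qquad\beta=O(\lambda^2).
\]
Let $\ell=\ell_{--}$ be the dual eigenvector of $\sM(V_\lambda)$. It extends to $\cA_{\kappa/2,N-1}$ by Proposition \ref{prop:map}(1). Applying it to \eqref{eq:ward} gives
\begin{equation}\label{eq:two}
\Lambda_{--}\,\ell\big(J_\om(V_\lambda)\big)=\gamma^{-1}\,\ell\big(J_\om(V_\lambda+\beta F_4)\big),\qquad\om=\pm .
\end{equation}
We compare these two identities. The ratio
\[
t_\lambda(s)=\frac{\ell(J_+(V_\lambda+sF_4))}{\ell(J_-(V_\lambda+sF_4))}
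\]
is analytic near $(\lambda,s)=(0,0)$, and $t_0'(0)=1/(4\pi)$ by \eqref{eq:anomaly}. So $t_\lambda$ is injective on a fixed disc, for all small $\lambda$. By \eqref{eq:two}, $t_\lambda(0)=t_\lambda(\beta)$. Hence $\beta=0$. Now \eqref{eq:two} with $\om=-$ gives $\Lambda_{--}=\gamma^{-1}$. The remaining claims follow from (S1), (S2) and the uniqueness in the implicit function theorem.
\end{proof}

\subsection{Correlations at the fixed point}
Iterating $\sM(V_\lambda)$ contracts the non-constant part of any $F\in\cA_0$ geometrically. The constant part therefore converges to a number $\langle F\rangle_*$, with $|\langle F\rangle_*|\le C\|F\|_0$. Define
\begin{equation}\label{eq:G}
G_{aa'}(x)=\sum_{j\in\Z}(\Lambda_a\Lambda_{a'})^j\,\mathsf g_{aa'}(\gamma^{-j}x),\qquad\mathsf g_{aa'}(x)=\big\langle\sC(V_\lambda)(O_a,\tau_xO_{a'})\big\rangle_* .
\end{equation}
By \eqref{eq:Cbound}, $\mathsf g_{aa'}(x)=O((1+|x|)^{-4})$. The same holds for its gradient, because on band-limited fields a derivative of $\tau_xO_{a'}$ replaces one field by $\partial\t\psi$, whose kernel is a Schwartz function. Thus $G_{aa'}$ is locally Lipschitz on $\R^2\setminus\{0\}$, is analytic in $\lambda$, and satisfies
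\[
G_{aa'}(\gamma x)=\Lambda_a\Lambda_{a'}G_{aa'}(x).
\]
For real $\lambda$, the symmetries (S1)--(S4) leave only the components
\begin{equation}\label{eq:Gform}
G_{+-,-+}=G_{-+,+-}=\frac{p_0}{|x|^{2\nu}},\quad G_{\om\om,\om\om}=\frac{p_1}{(x_0+i\om x_1)^2},\quad G_{++,--}=G_{--,++}=\frac{p_2}{|x|^2}.
\end{equation}
Here the $p_i$ are real Lipschitz functions of $\log|x|$ with period $\log\gamma$.

At $\lambda=0$, the terms $j\ge0$ of \eqref{eq:G} sum to the covariance of $O_a$ and $\tau_xO_{a'}$ under $P_{\chi/D}$. The kernel of $\chi/D_\om$ is asymptotic to $1/(2\pi(x_0+i\om x_1))$. Wick's rule and analyticity then give
\begin{equation}\label{eq:pi}
p_0,\,p_1=(2\pi)^{-2}+O(\lambda),\qquad p_2=O(\lambda).
\end{equation}

\section{Comparison between lattice and continuum model, and proof of Theorems \ref{th:1}--\ref{th:2}}\label{sec:proof}

Given $q$ and $v$, define the reference operator
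\begin{equation}\label{eq:Dref}
\cD_*(k)=1-e^{ik_0}\big(1-v\,\mathsf e(k_1)\big),\qquad\mathsf e(k_1)=\frac{\cos q-\cos k_1}{\sin q}.
\end{equation}
It vanishes only at the points $(0,\om q)$, where its linear part is $vD_\om$. Put $\bar x=\eta(vx_0,x_1)$, and let $m_a$ be the axial charge of $O_a$. The following statement is proved in Section \ref{sec:RG}.

\begin{Proposition}\label{prop:comp}
Let $\gamma$ be large and $\eps>0$ small. There are $\eta>0$ and $K$ such that, in the region \eqref{eq:region}, one can choose real numbers $q,v,\lambda$ with the following properties.
\begin{enumerate}
\item $\lambda=O(w)$, and $q,v$ obey the estimates of Theorem \ref{th:1}.
\item Along good tori, $\PP_L$ converges locally to a measure $\PP$. For invariant local $f,f'$,
\begin{equation}\label{eq:comp}
\E(f;\tau_xf')=\sum_{a,a'}c_a(f)\,c_{a'}(f')\,e^{im_{a'}qx_1}G_{aa'}(\bar x)+O(|x|^{-5/2}).
\end{equation}
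The coefficients $c_a(\rho_0)$ are real, equal $\eta+O(w)$, and are invariant under $a\mapsto-a$.
\item On large good tori, $Z_{\theta,\varpi}=\mathcal N_L\det_{\theta,\varpi}(\cD_*)\,(1+O(\eps))$. Here $\mathcal N_L\ne0$ is independent of $\theta,\varpi$, and the constant in $O(\eps)$ is independent of $\eps,\eta,w$.
\item The perturbed model of Proposition \ref{prop:grass}(3) has a translation invariant Gibbs state $\PP_t$ for small $t$, and $\PP_t\to\PP$ locally as $t\to0$.
\end{enumerate}
\end{Proposition}

\subsection{Proof of Theorem \ref{th:1}}
Let $\PP'$ be a translation invariant Gibbs state, and let $f$ be the indicator of an invariant local event. The perturbation in (4) adds $\log(1+t)\sum_x\tau_x(f+\tilde f)$ to $-H$. Translation invariant Gibbs states are tangent to the pressure, which is convex \cite[Chapters 15--16]{G}. Hence, for $t>0$,
\[
\E_{-t}(f+\tilde f)\le\E'(f+\tilde f)\le\E_t(f+\tilde f).
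\]
Let $t\to0$, and note that $\PP$ is reflection invariant. It follows that, on increments, $\PP$ is the average of $\PP'$ and its reflection. By \eqref{eq:comp}, $\PP$ is mixing, hence extremal among the translation invariant laws of the increments. So $\PP'=\PP$ on increments.

Write $\mathcal C(x)=\E(\rho_0;\rho_x)$. Equations \eqref{eq:Gform} and \eqref{eq:comp} give \eqref{eq:main}, except that the $A_i$ are so far Lipschitz functions of $\log r$ with period $\log\gamma$. By \eqref{eq:pi} they satisfy the stated estimates. It remains to show that they are constant.

Repeat the construction with a second value $\gamma'$ such that $\log\gamma'/\log\gamma$ is irrational. This gives a second expansion of the same function $\mathcal C$. If two continuous periodic functions with incommensurate periods differ by $o(1)$ at infinity, both are constant, because the multiples of one period are dense modulo the other. We apply this fact twice. First,
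\[
\mathcal C(t,0)-\mathcal C(t,1)=(1-\cos2q)\,A_0(\log vt)\,(vt)^{-2\nu}+O(t^{-5/2}).
\]
The coefficient is bounded away from zero. So both expansions have the same $\nu$, and $A_0$ is constant. Second, average $\mathcal C$ over $\lfloor|x|^{1/2}\rfloor$ consecutive values of $x_1$. The oscillating term becomes $O(|x|^{-2\nu-1/2})$, and the others change by $O(|x|^{-5/2})$. So the non-oscillating parts of the two expansions differ by $o(|x|^{-2})$. On the two axes, this shows that $A_2+A_1$ and $A_2-A_1$ are constant.\qed

\subsection{Proof of Theorem \ref{th:2}}
Let $\mathsf h(k)=M\log(1-v\,\mathsf e(k))$. Taking the product over $k_0$ gives
\[
\det\nolimits_{\theta,\varpi}\cD_*=\prod_{k:\ e^{ikL}=(-1)^{\theta_1}}\big(1-(-1)^{\theta_0}\varpi\,e^{\mathsf h(k)}\big).
\]
Consequently $\frac12\sum_\theta c_\theta\det_{\theta,\varpi}\cD_*=\sum_N\varpi^NZ^0_N$. Here $Z^0_N$ is the sum of $\exp\sum_{k\in S}\mathsf h(k)$ over the sets $S$ of $N$ momenta with $e^{ikL}=(-1)^{N+1}$.

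The function $\mathsf h$ is positive exactly for $|k|<q$, and
\[
|\mathsf h(k)|\ge cL\big||k|-q\big|,\qquad\mathsf h'(\pm q)=\mp L(1+o(1)).
\]
Changing the occupation of the $j$-th momentum from $\pm q$, away from its optimal value, thus costs a factor at most $Ce^{-cj}$. This bound dominates all the sums below. It also gives $|\det_{\theta,\varpi}\cD_*|\le C\sum_NZ^0_N$.

Suppose that $N-Lq/\pi$ is bounded. The largest term of $Z^0_N$ comes from the $N$ momenta closest to $0$. By the Euler--Maclaurin formula for the midpoint rule, its logarithm is
\[
\frac L{2\pi}\int_{-\pi N/L}^{\pi N/L}\mathsf h+\frac\pi6+o(1)=\frac L{2\pi}\int_{-q}^q\mathsf h+\frac\pi6-\frac\pi2\Big(N-\frac{Lq}\pi\Big)^2+o(1).
\]
Moving a momentum near $\pm q$ so that $|k|$ increases by $2\pi j/L$ multiplies a term by $e^{-2\pi j}(1+o(1))$, whatever $N$ is. Hence the normalized weights $Z^0_N$ approach, in total variation, the normalized weights $e^{-\frac\pi2(N-Lq/\pi)^2}$. By \eqref{eq:grass} and Proposition \ref{prop:comp}(3),
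\[
\E_L(\varpi^{\cW})=\frac{\sum_N\varpi^NZ^0_N}{\sum_NZ^0_N}+O(\eps).
\]
Fourier inversion on $\Z_p$ concludes the proof, if $\eps$ is small in terms of $\eps_0$.\qed

\section{Renormalization Group analysis}\label{sec:RG}

We prove Proposition \ref{prop:comp}. The parameters are chosen in the order $\gamma,\eps,\eta,\kappa_1,K$. Constants $C_\eta$, and those in $O(w)$, may depend on $\eta$ but not on $w$.

\subsection{The first integration step}\label{sec:first}
Given $\mu$ and a small $s=(s_1,s_2)\in\R^2$, define $q$ and $v$ by
\begin{equation}\label{eq:qv}
\mu+2\zeta\cos q+\frac{2\zeta s_1\sin q}{1+s_2}=0,\qquad v=\frac{2w\zeta\sin q}{1+s_2}.
\end{equation}
These equations say precisely that
\begin{equation}\label{eq:ct}
\cD=\cD_*+ve^{ik_0}\big(s_1+s_2\,\mathsf e(k_1)\big).
\end{equation}
We treat the last term as a counterterm and add it to $U$. The resulting lattice interaction has norm at most $C_\eta w(|s|+w)$ per site.

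Near $(0,\om q)$, write $k=(0,\om q)+\eta(vk'_0,k'_1)$ and $\cD_*(k)=\eta v\,(D_\om+R_\om)(k')$. The remainder $R_\om$ vanishes at $0$ together with its gradient. It is $O(\eta)$, with each of its derivatives, for $|k'|\le4$. Define $g^{\rm uv}$ by
\[
\frac1{\cD_*}=g^{\rm uv}+\frac1{\eta v}\sum_\om\frac\chi{D_\om+\chi R_\om}(k').
\]
Then $g^{\rm uv}$ is smooth and vanishes near the zeros of $\cD_*$. Accordingly, the lattice field is the sum of a field of covariance $g^{\rm uv}$ and of
\begin{equation}\label{eq:sub}
\sqrt\eta\sum_\om e^{\pm i\om qx_1}\psi^\pm_\om(\bar x).
\end{equation}
The $\psi_\om$ are integrated against the normalized version of $P_{\chi/D}\,e^{-(\psi^+,R\psi^-)}$.

We need bounds on $g^{\rm uv}$ that are uniform as $w\to0$. Let $g^0=(1-(1-w)e^{ik_0})^{-1}$, whose kernel is $\mathbf 1_{x_1=0}\mathbf 1_{x_0\ge0}(1-w)^{x_0}$. Outside the regions $|k'|\le1$ we have $|\cD_*|\ge c_\eta(w+|k_0|)$, while $\cD_*-1/g^0=O(w)$. Hence
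\[
\big|\partial_{k_0}^l\partial_{k_1}^{l'}(g^{\rm uv}-g^0)\big|\le C_{\eta,l,l'}\,w\,(w+|k_0|)^{-2-l}.
\]
The same bound holds for the derivatives of the left side in $q$ and $\log v$. So $g^{\rm uv}-g^0$ has a Gram constant at most $C_\eta$, and its kernel decays faster than any power of $w|x_0|+|x_1|$, uniformly in $w$. The kernel of $g^0$ is the indicator of $x_0\ge0$ times a positive definite function. Lemma \ref{lem:PS} therefore gives $g^{\rm uv}$ a determinant bound $C_\eta$. Its decay constant in Lemma \ref{lem:tree} is at most $C_\eta/w$.

The product of this decay constant and the norm of the interaction is at most $C_\eta(|s|+w)$. So the integration over $g^{\rm uv}$ converges, if $\kappa_1$ is large and $s,w$ are small. In the result we substitute \eqref{eq:sub}, with smoothed fields. Poisson summation turns the lattice sum of the terms of axial charge $m$ into $(\eta^2v)^{-1}\sum_G\int dx\,e^{iQ_{0,\xi}\cdot x}$. We keep the admissible terms, of which there are at most $(2n+1)^2$ for each monomial of degree $n$. Finally we add $-\sum_\om\tilde\psi^+_\om R_\om\tilde\psi^-_\om$. This defines an interaction
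\[
V_0=V_0^{\rm free}+V_0^{\rm int},
\]
invariant under (S1) and (S2). Here $V_0^{\rm free}$ is the quadratic interaction obtained when $U=0$, and
\begin{equation}\label{eq:V0}
\|V_0^{\rm free}\|_{10}\le C\eta+C_\eta|s|,\qquad\|V_0^{\rm int}\|_{10}\le C_\eta w .
\end{equation}
We choose the parameters so that $\|V_0\|_{10}\le\eps$.

In the norm $\|\cdot\|_9$, the two parts are Lipschitz in $(\mu,s)$, with constants $C_\eta$ and $C_\eta w$ respectively. Indeed, a variation of the covariance is controlled by Cauchy's estimate. Differentiating the smoothed version of \eqref{eq:sub} in $q$ or $\log v$ costs one moment and a factor equal to the degree.

Since $g^{\rm uv}$ vanishes near $(0,\om q)$, the local part of $V_0^{\rm free}$ can be read off from \eqref{eq:ct}:
\begin{equation}\label{eq:freeloc}
\sigma_\om=s_1/\eta,\qquad\delta_\om=-(s_2+vs_1)/2 .
\end{equation}
The same step maps $O_f$ to an observable $F_0\in\cA_{10}$. For the product $f\,\tau_xf'$, Lemma \ref{lem:tree}(b) and Proposition \ref{prop:grass}(2) give the product of the two images, plus a term whose norm $\|\cdot\|_0$ is $O(|x|^{-4})$.

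\subsection{The flow and the choice of the counterterms}\label{sec:flow}
We work with interactions invariant under (S2), for which the couplings do not depend on $\om$. Under (S1) they are real. Write $V=V_\lambda+y$, where $\lambda$ is the quartic coupling of $V$. Split $y=(\sigma,\delta,Y)$, where $Y$ consists of $z(y)$ and $(1-\cL)y$. By Proposition \ref{prop:map}, the recursion $V_{j+1}=\sR_jV_j$ reads
\begin{equation}\label{eq:flow}
\begin{aligned}
Y_{j+1}&=\mathsf AY_j+\mathsf n^Y_j,&\lambda_{j+1}&=\lambda_j+l^\lambda Y_j+\mathsf n^\lambda_j,\\
\sigma_{j+1}&=\gamma\sigma_j+l^\sigma Y_j+\mathsf n^\sigma_j,\qquad&\delta_{j+1}&=\delta_j+l^\delta Y_j+\mathsf n^\delta_j .
\end{aligned}
\end{equation}
Here $\|\mathsf A^j\|\le C\gamma^{-0.9j}$ and the $l$'s are bounded functionals. The functions $\mathsf n_j(\lambda_j,y_j)$ are analytic and of second order, uniformly in $j$. By Theorem \ref{th:3} they vanish at $y_j=0$. Hence
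\begin{equation}\label{eq:nbound}
\|\mathsf n_j\|\le C(|\lambda_j|+\|y_j\|)\,\|y_j\| .
\end{equation}

Give sequences the norm $\sup_j(|\lambda_j|+\gamma^{3j/4}\|y_j\|)$. Sum the first line of \eqref{eq:flow} forward from $j=0$, and the second line backward from infinity. This expresses the sequence as a bounded linear function of $(\lambda_0,Y_0)$ and of $(\mathsf n_j)$, the latter measured by $\sup_j\gamma^{3j/4}\|\mathsf n_j\|$. By \eqref{eq:nbound} and Cauchy's estimate, the resulting equation is a contraction in a small ball. For small $(\lambda_0,Y_0)$ there is thus a unique small solution, analytic in these data. With $\lambda=\lim_j\lambda_j$, it satisfies
\begin{equation}\label{eq:conv}
\|V_j-V_\lambda\|_{10}\le C\eps\gamma^{-3j/4}.
\end{equation}
Let $\Phi_{q,v}(V_0)$ be the couplings $(\sigma,\delta)$ of $V_0$ minus the initial values required by this solution. We have to solve $\Phi_{q,v}(V_0)=0$. We use two observations.

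(a) If $V_0$ is quadratic, then $\Phi_{q,v}(V_0)=(\sigma,\delta)$ and $\lambda=0$. Indeed, since $f$ vanishes near $k=0$, the quadratic interactions with $\sigma=\delta=0$ form an invariant subspace. On it the flow converges to $0$ at the required rate.

(b) At fixed $V_0$, the map $\Phi_{q,v}$ is Lipschitz in $(q,\log v)$ with constant $C_\eta\|V_0^{\ne}\|_{10}$. To see this, note that $(\sR_jV)^{\ne}$ vanishes when $V^{\ne}=0$. Proposition \ref{prop:map}(2) then gives $\|V_j^{\ne}\|_{10}\le\gamma^{-7j/4}\|V_0^{\ne}\|_{10}$. The parameters enter $\sR_j$ only through the $Q_{j,\xi}$ with $\xi\ne0$. For an admissible term of degree $n$, their derivatives are at most $C_\eta n\gamma^j$. The factor $n$ is absorbed in passing from $\kappa$ to $\kappa/2$. By Lemma \ref{lem:tree}(c), changing the parameters by $u$ changes $\sR_jV_j$ by at most $C_\eta|u|\gamma^{-3j/4}\|V_0^{\ne}\|_{10}$ in $\|\cdot\|_9$. The contraction, applied with $N=9$, proves the claim.

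Now $V_0^{\ne}$ is part of $V_0^{\rm int}$. By (a), (b), the analyticity of $\Phi$, and Section \ref{sec:first},
\[
\Phi_{q,v}(V_0)=\big(s_1/\eta,\ -(s_2+vs_1)/2\big)+\Phi^{\rm int}(\mu,s),
\]
where $\Phi^{\rm int}$ and its Lipschitz constant are $O(w)$. A further contraction gives a real solution $s(\mu)$, which is $O(w)$ and has Lipschitz constant $O(w)$. Together with \eqref{eq:qv}, this proves the estimates on $q$ and $v$. By (a) and \eqref{eq:V0}, $\lambda=O(w)$. This proves Proposition \ref{prop:comp}(1).

\subsection{Thermodynamic limit}\label{sec:thermo}
Consider a good torus. After $j$ steps it becomes a continuum torus $\mathbb T_j$, with sides between $L_j=\eta\gamma^{-j}L$ and $2L_j$. Let $j_L$ be the last step with $L_j\ge1$. The fields are periodic up to phases, and the integrands in \eqref{eq:int} are periodic. Since $|\sin Lq|\ge1/2$, all momenta satisfy $|k_1|\ge\pi/(6L_j)$. For $j\le j_L$, the Riemann sums of $|f|$ and $|\chi/D|$ are therefore bounded by an absolute constant. This fixes the constant $b$ of Section \ref{sec:IR}.

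In the first step, the periodization of $g^{\rm uv}-g^0$ has a Gram bound in the same way. For $0\le x_0,y_0<M$, the periodization of $g^0(x-y)$ in the vertical direction adds to it a bounded multiple of $\mathbf 1_{x_1=y_1}(1-w)^{x_0}(1-w)^{M-y_0}$. So Lemma \ref{lem:PS} still applies.

By Lemma \ref{lem:tree}(d), the exact integration on the torus is described by maps $\sR^L_j$ and $\sM^L_j$ on the same spaces $\cB$ and $\cA$. They are analytic and bounded as in Proposition \ref{prop:map}(1). The bounds $C_0\gamma$ and $C_0\gamma^{-1}$ on the norms of $d\sR$ and $\sM(0)$ persist, since they use only the determinant bound. Let $V^L_j$ be the exact interaction after $j$ steps. Then $\|V_0^L-V_0\|_4=O(L^{-4})$, with a constant depending on $w$. Near the origin, $\sR^L_j$ has Lipschitz constant at most $\gamma^3/2$. Hence
\[
\|V^L_{j+1}-V_{j+1}\|_4\le\tfrac12\gamma^3\|V^L_j-V_j\|_4+C\eps L_j^{-3}.
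\]
By induction, for large $L$,
\begin{equation}\label{eq:fv}
\|V^L_j-V_j\|_4\le C\eps L_j^{-3},\qquad0\le j\le j_L .
\end{equation}
The last torus has area at most $2\gamma^2$. On it, the determinant bound gives $\int P_{\chi/D}\,e^{V^L_{j_L}}=1+O(\eps)$. It also shows that the normalized expectation of any $F$ is at most $2\|F\|_0$ in modulus.

Each step $j<j_L$ contributes two constants to the logarithm of the partition function. One is $|\mathbb T_j|$ times the deleted constant with $\xi=0$. The other is $\sum_{\om,k}\log(1+z(V^L_j)\chi(k))$. By \eqref{eq:fv}, Lemma \ref{lem:tree}(d) and Poisson summation, each equals $|\mathbb T_j|$ times its density in infinite volume, up to $C\eps L_j^{-1}$. These densities do not depend on $\theta,\varpi$, and the errors sum to $O(\eps)$.

The same argument applies to the normalization $\int P_{\chi/D}\,e^{-(\psi^+,R\psi^-)}$, which is the case $U=0$, $s=0$. The constant from the first step depends on $\theta,\varpi$ only through an error $O(ML\cdot L^{-4})$. This proves Proposition \ref{prop:comp}(3). In particular, $Z_{\theta,\varpi}\ne0$.

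In the norm $\|\cdot\|_0$, both $\sM^L_j(V_j^L)$ and $\sM_j(V_j)$ contract the non-constant part of an observable by at least a factor $2$. They change the constant part by at most $C$ times the norm of the non-constant part. For fixed $j$, the first operator converges strongly to the second, by Lemma \ref{lem:tree}(d) and density. So the normalized expectation of $F$ at step $j$ converges, for every $\theta$, to
\begin{equation}\label{eq:state}
\langle F\rangle_j=\lim_{i\to\infty}\ \text{constant term of }\sM_i(V_i)\cdots\sM_j(V_j)F .
\end{equation}
The coefficients $c_\theta Z_{\theta,1}/\sum_{\theta'}c_{\theta'}Z_{\theta',1}$ sum to $1$, and they are bounded by Proposition \ref{prop:grass}. Therefore $\E_L(f)\to\langle F_0\rangle_0$, which proves the existence of $\PP$.

The whole construction applies to the perturbed model. Its counterterms depend continuously on $t$, being fixed points of uniform contractions. The same is then true of any finite number of steps, and the convergence in \eqref{eq:state} is uniform. This proves Proposition \ref{prop:comp}(4).

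\subsection{Asymptotic behavior of the correlations}
Put $F_{j+1}=\sM_j(V_j)F_j$, and define $F'_j$ similarly from $f'$. We take norms modulo constants. By \eqref{eq:conv}, $\sM_j(V_j)-\sM(V_\lambda)=O(\gamma^{-3j/4})$. This is summable, so $\|F_j\|\le C\gamma^{-0.99j}\|F_0\|$. Hence
\[
H_j=(\sM_j(V_j)-\sM(V_\lambda))F_j=O(\gamma^{-1.74j}).
\]
Duhamel's formula and the spectral decomposition of $\sM(V_\lambda)$ give
\begin{equation}\label{eq:Fj}
F_j=\sum_ac_a\Lambda_a^jO_a+O(\gamma^{-1.7j}),\qquad c_a(f)=\ell_a(F_0)+\sum_{j\ge0}\Lambda_a^{-j-1}\ell_a(H_j).
\end{equation}

At step $j$, a lattice translation by $x$ acts as
\[
T_x:\ \psi^\pm_\om(\cdot)\mapsto e^{\pm i\om qx_1}\psi^\pm_\om(\cdot+\gamma^{-j}\bar x).
\]
It leaves \eqref{eq:int} invariant, and so commutes with the flow of observables. On band-limited fields, $\sM_j(FF')=(\sM_jF)(\sM_jF')+\sC_j(F,F')$. Iterating this identity, and using the end of Section \ref{sec:first}, we obtain
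\[
\E(f;\tau_xf')=\sum_{j\ge0}\big\langle\sC_j(V_j)(F_j,T_xF'_j)\big\rangle_{j+1}+O(|x|^{-4}).
\]
By \eqref{eq:conv} and \eqref{eq:state}, $|\langle F\rangle_j-\langle F\rangle_*|\le C\gamma^{-3j/4}\|F\|_0$. In the $j$-th term, replace $V_j$ by $V_\lambda$, replace $\langle\cdot\rangle_{j+1}$ by $\langle\cdot\rangle_*$, and insert the leading terms of \eqref{eq:Fj}. By \eqref{eq:Cbound}, the total error is at most a constant times
\[
\sum_{j\ge0}\gamma^{-2.69j}(1+\gamma^{-j}|\bar x|)^{-4}=O(|x|^{-5/2}).
\]
Adding the terms $j<0$ of \eqref{eq:G} costs $O(|x|^{-4})$. This proves \eqref{eq:comp}.

Finally, let $f=\rho_0$. The symmetries (S1) and (S2) give $c_a=c_{-a}\in\R$. Compare with the case $U=0$, $s=0$, $O_f=E_0$, at the same $q$ and $v$. There everything is quadratic, $z=0$ at all steps, and every fluctuation covariance vanishes near zero momentum. So $\mathfrak m_a(F_j)=\eta\gamma^{-j}$ and $c_a=\eta$. The actual $V_0$ and $F_0$ differ from those of this case by $O(w)$. The series in \eqref{eq:Fj} is linear in $F_0$, and is bounded and analytic in $(\lambda_0,Y_0)$. Hence $c_a=\eta+O(w)$. This completes the proof of Proposition \ref{prop:comp}.\qed

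\appendix
\section{Bounds on one Gaussian integration}

A covariance $g$ has \emph{determinant bound} $b$ if
\[
\big|\det\big(\langle u_i,u'_j\rangle\,g(x_i,y_j)\big)_{i,j\le n}\big|\le b^{2n}
\]
for all $n$, all points, and all unit vectors $u_i,u'_j$. If $g$ has an integrable symbol, Gram's inequality allows us to take for $b^2$ the integral of its modulus, divided by $(2\pi)^2$. On a torus the integral is replaced by the Riemann sum. We also use the following result of Pedra and Salmhofer \cite[Theorem 1.3]{PS}.

\begin{Lemma}\label{lem:PS}
Let $g(x,y)=\sum_l\langle v^l_x,v'^l_y\rangle\,\mathbf 1_l(x,y)$ be a finite sum, with $\|v^l_x\|,\|v'^l_y\|\le b_l$. Suppose that each $\mathbf 1_l$ is either $1$ or the indicator of $t_l(x)\ge t_l(y)$, for some real function $t_l$. Then $g$ has determinant bound $\sum_lb_l$.
\end{Lemma}

The next lemma holds on $\R^2$. It also holds on $\Z^2$, with sums in place of integrals and with the distance $w|x_0|+|x_1|$. Let $g$ decay faster than any power and have determinant bound $b\ge1$. Its \emph{decay constant} $\mathfrak a$ is the sum of the $L^1$ and $L^\infty$ norms of $(1+|x|)^{10}g(x)$. For observables $F_i$ and real vectors $Q_i$, put
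\[
\cE_n=\int dx_2\cdots dx_n\,e^{i\sum_{i\ge2}Q_i\cdot x_i}\,\cE^T_g(F_1;\tau_{x_2}F_2;\dots;\tau_{x_n}F_n),
\]
and let $\mathfrak b_N=n!\,(C\mathfrak a)^{n-1}\prod_i\|F_i\|_{\kappa+4b,N}$, with $C$ an absolute constant. All weight indices below are at most $10$.

\begin{Lemma}\label{lem:tree}\leavevmode
\begin{itemize}
\item[(a)] $\|\cE_n\|_{\kappa,N}\le\mathfrak b_N$.
\item[(b)] If $x_2$ is fixed instead of integrated, the norm $\|\cdot\|_{\kappa,0}$ is at most $(1+|x_2|)^{-N}\mathfrak b_N$.
\item[(c)] $\|\partial_{Q_i}\cE_n\|_{\kappa,N}\le\mathfrak b_{N+1}$.
\item[(d)] Consider a torus with sides at least $L\ge1$, on which the fields are periodic up to phases and $e^{iQ_i\cdot x}\tau_xF_i$ is periodic for $i\ge2$. Let $g^L$ be the corresponding periodization of $g$. Suppose that the convex combinations of $g$ and $g^L$ have determinant bound $b$. Then the torus version of $\cE_n$ is represented by an observable $\cE^L_n$ that satisfies (a), and
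\[
\|\cE^L_n-\cE_n\|_{\kappa,N}\le C_gL^{-4}\,\mathfrak b_{N+4}.
\]
\end{itemize}
\end{Lemma}

\begin{proof}
We use the tree formula of Battle, Brydges, Federbush and Kennedy \cite[Section 4 and Appendix A.3]{GM}. It writes the truncated expectation of $n$ even monomials as a signed sum, over the sets of $n-1$ pairings that connect them into a tree. Each term is the product of $g$ over these pairings, times a probability average of determinants. The entries of a determinant are $\langle u_i,u_{i'}\rangle g(x-y)$, where $x,y$ are the positions of the remaining fields, $i,i'$ are the monomials containing them, and the $u_i$ are unit vectors.

Suppose that a monomial of degree $m$ has $d$ tree lines. Each of its other fields is either external or in the determinant. The sum over these choices, with their weights, is at most
\[
d!\binom md(\kappa+b)^{m-d}\le d!\,(\kappa+2b)^m .
\]
For $n\ge2$ there are $(n-2)!/\prod_i(d_i-1)!$ trees with degrees $d_i$. The sum of $\prod_id_i$ over the degree sequences is at most $C^{n-1}$.

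Let $\Omega$ be $2^n$ times the product of the factors $1+\max|y|$ of the $n$ kernels and of the factors $1+|x-y|$ of the tree lines. Every field, and every $x_i$, is within distance $\Omega-1$ of the origin. Integrating the $x_i$ from the leaves inward gives (a); for $n=1$ the weight does not increase. Part (c) follows from $|x_i|\le\Omega$. For (b), insert $1\le\Omega^N(1+|x_2|)^{-N}$, and bound one line on the path from the first vertex to the second in $L^\infty$.

For (d), expand $g^L$ as a sum over images on each tree line. The whole integrand is periodic in each $x_i$. So these sums combine with the integrals over the torus into integrals over the plane. We obtain the same expression as for $\cE_n$, with $g$ on the tree lines and $g^L$ in the determinant. This defines $\cE^L_n$, and the proof of (a) applies to it.

Moreover, $|g^L(x)-g(x)|\le C_gL^{-4}(1+|x|)^4$. Interpolate linearly between the two covariances, and expand the derivative in minors. Two determinants of size $l$ then differ by at most $C_gL^{-4}\Omega^4\,l^2b^{2l-2}$. The factor $l^2\le4^l$ is absorbed by doubling $b$.
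\end{proof}

\end{document}
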